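# A STOPPING TIME APPROACH TO DISORDERED COPOLYMERS WITH ADSORPTION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caravenna, Giacomin and Zambotti determined the scaling limits of a copolymer with adsorption whose charges are periodic. We treat independent random charges whose law is periodic, assuming only a first moment. Under an explicit nondegeneracy condition, we obtain the scaling limits in the whole phase diagram, critical points included. Whenever the free energy vanishes, the polymer touches the interface only near its endpoints and rescales to a Brownian meander or excursion. The skew Brownian regime of the periodic model is thus destroyed by arbitrarily weak disorder. We also show that the transition is of infinite order: at distance $\delta$ from the critical adsorption strength, the free energy is at most $C\exp(-c\,\delta^{-1/3})$. The main tool is a stopping time bound on how often the partition function comes close to a level before crossing it.

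## 1. Introduction and main results

### 1.1. Two motivating models

Let $S$ be a random walk with law $\mathbf P$ and $S_0=0$. Its steps equal $\pm1$ with probability $p\in(0,1/2]$ each, and $0$ otherwise. We set $\operatorname{sign}(S_n)=+1,0,-1$ when the bond from $S_{n-1}$ to $S_n$ is respectively above, on or below the axis. Given $\lambda>0$, $v\in\mathbb R$ and a real sequence $\eta$, the *pinning model* and the *copolymer model* have Hamiltonians

$$\sum_{n=1}^N(\lambda\eta_n+v)\mathbf 1_{\{S_n=0\}}\qquad\text{and}\qquad\lambda\sum_{n=1}^N(\eta_n+v)\operatorname{sign}(S_n).$$

For periodic charges, Theorem 1.3 of [7] gives the diffusive limits of a model that contains both. The limit is zero in the localized regime and a meander or an excursion in the strictly delocalized regime. At criticality it is of skew Brownian type.

For i.i.d. charges the picture is incomplete. To our knowledge the limit has not been identified at the critical point of either model, nor in the whole interior of the delocalized region of the copolymer. We settle these cases, in a framework that also includes periodic charges.

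### 1.2. A general model

The model of [7] has four sequences of charges $\omega^{(+1)},\omega^{(-1)},\omega^{(0)},\widetilde\omega^{(0)}$. Put

$$\xi_n:=\omega^{(-1)}_n-\omega_n^{(+1)},\qquad\zeta_n:=\omega_n^{(0)},\qquad\chi_n:=\widetilde\omega_n^{(0)}-\omega_n^{(+1)}.$$

Up to a term that does not depend on $S$, its Hamiltonian is

$$\mathcal H_N(S)=\sum_{n=1}^N\Big(\xi_n\mathbf 1_{\{\operatorname{sign}(S_n)=-1\}}+\zeta_n\mathbf 1_{\{S_n=0\}}+\chi_n\mathbf 1_{\{\operatorname{sign}(S_n)=0\}}\Big).\tag{1.1}$$

The free and constrained polymer measures $\mathbf P^{\rm f}_{N,\omega}$ and $\mathbf P^{\rm c}_{N,\omega}$ have densities $e^{\mathcal H_N}/Z_N^{\rm f}$ and $e^{\mathcal H_N}\mathbf 1_{\{S_N=0\}}/Z_N^{\rm c}$ with respect to $\mathbf P$.

**Standing assumption.** Under a law $\mathbb P$, the vectors $(\xi_n,\zeta_n,\chi_n)$, $n\in\mathbb Z$, are independent and integrable, and their law is $T$-periodic in $n$.

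Deterministic periodic charges are allowed. Without loss of generality $T$ is even and, exchanging the solvents if necessary,

$$h:=-\frac1T\sum_{n=1}^T\mathbb E\,\xi_n\ge0 .$$

When $p=1/2$, all times at which the walk is required to be at zero are understood to be even.

Let $K$ be the law of the first return of $S$ to zero, and let $\overline K(n):=\sum_{k>n}K(k)$. Classically, $n^{3/2}K(n)$ and $n^{1/2}\overline K(n)$ have positive finite limits. Define $V$ by $V_0=0$ and $V_n-V_{n-1}=\xi_n$. A complete excursion from $i$ to $j$ has weight

$$M(i,j):=K(j-i)\,e^{\zeta_j}\,\frac{1+e^{V_j-V_i}}2\quad(j-i\ge2),\qquad M(j-1,j):=K(1)e^{\zeta_j+\chi_j},\tag{1.2}$$

and an incomplete one has weight $M^{\rm f}(i,j):=\overline K(j-i)(1+e^{V_j-V_i})/2$. For $m\le n$ set

$$Z_{m,n}:=\sum_{k\ge0}\ \sum_{m=t_0<\dots<t_k=n}\ \prod_{r=1}^kM(t_{r-1},t_r),\qquad Z^{\rm f}_{m,n}:=\sum_{k=m}^nZ_{m,k}M^{\rm f}(k,n).$$

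Thus $Z_{n,n}=1$, $Z^{\rm c}_N=Z_{0,N}=:Z_N$ and $Z_N^{\rm f}=Z^{\rm f}_{0,N}$. The variable $Z_{m,n}$ is positive and depends only on the charges in $(m,n]$. Moreover,

$$Z_{l,n}\ge Z_{l,m}Z_{m,n},\qquad\quad Z_{m,n}\ge c\,(n-m)^{-3/2}e^{\zeta_n}\quad(n-m\ge2).\tag{1.3}$$

Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $p$, on $\mathbb P$ and on exponents that have been fixed.

The $n$th bond contributes to $e^{\mathcal H_N}$ one of the *bond weights*

$$1,\qquad e^{\xi_n},\qquad e^{\zeta_n},\qquad e^{\xi_n+\zeta_n},\qquad e^{\zeta_n+\chi_n}.$$

If $p=1/2$ we delete the last weight from this list, and for odd $n$ we keep only the first two.

**Definition 1.1.** The charges are *disordered* if, for some $n$, no linear combination of the bond weights with all coefficients strictly positive is a.s. constant. They are *exceptional* if they are not disordered and the sequence $\mathbb EZ_n$ is bounded but not summable.

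Both models of Section 1.1 are disordered when the $\eta_n$ are i.i.d., integrable and nonconstant. By [7, Theorem 1.2], the periodic charges of that paper are exceptional exactly in its critical case $\delta^\omega=1$.

### 1.3. The free energy and the order parameter

By (1.3) and Kingman's theorem, $N^{-1}\log Z_N$ converges along $T\mathbb N$, a.s. and in $L^1$, to a constant $\mathrm F\ge0$. The polymer is *localized* if $\mathrm F>0$ and *delocalized* if $\mathrm F=0$.

Let $\mathrm F(\delta)$ be the free energy obtained by adding $\delta$ to every $\zeta_n$. Let $\widehat{\mathrm F}(\delta)$ be the one obtained by adding $\delta$ to every $\xi_n$, $\zeta_n$ and $\chi_n$. Delocalized charges are called *critical* if $\mathrm F(\delta)>0$ for all $\delta>0$, or if $h>0$ and $\widehat{\mathrm F}(\delta)>0$ for all $\delta>0$. This covers the critical curves of both motivating models.

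In [7] the regimes are distinguished by a Perron–Frobenius eigenvalue. Here that role is played by a moment exponent:

$$\theta_*:=\sup\{\theta\ge0:\ \mathbb EZ_n^\theta\le1\text{ for all }n\in T\mathbb N\}\in[0,\infty].$$

**Theorem 1.2 (Order parameter and summability).** *If $\mathrm F>0$ then $\theta_*=0$, and if $\mathrm F=0$ then $\theta_*\ge2/3$. If $\mathrm F=0$ and the charges are not exceptional, then*

$$\sum_{n\ge0}Z_{0,n}<\infty\qquad\text{and}\qquad\sum_{m\le0}Z_{m,0}<\infty\qquad\mathbb P\text{-a.s.}\tag{1.4}$$

*If in addition the charges are critical, then $\theta_*=2/3$.*

We shall see that $\mathrm F=0$ and $h=0$ force $V$ to be deterministic and periodic. Define

$$A^+:=\sum_{i\ge0}Z_i,\qquad B_N^+:=\sum_{j\le N}e^{\zeta_j}Z_{j,N}.$$

Set $A_N^-=B_N^-=0$ if $h>0$. If $h=0$, set

$$A_N^-:=\sum_{i\ge0}Z_ie^{V_N-V_i},\qquad B_N^-:=\sum_{j\le N}e^{\zeta_j+V_j-V_N}Z_{j,N}.$$

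All these series converge under (1.4), because (1.3) gives

$$e^{\zeta_j}Z_{j,N}\le CZ_{j-2,N}.\tag{1.5}$$

**Theorem 1.3 (Sharp asymptotic estimates).** *Suppose that $\mathrm F=0$ and that the charges are not exceptional. Then*

$$Z_N^{\rm f}\sim\tfrac12\overline K(N)\,(A^++A_N^-),\qquad Z^{\rm c}_N\sim\tfrac12K(N)\,(A^+B_N^++A_N^-B_N^-),$$

*in the sense that the ratios tend to $1$ in $\mathbb P$-probability.*

At a disordered critical point $Z_N^{\rm c}$ is therefore of order $N^{-3/2}$. At a periodic critical point it is of order $N^{-1/2}$.

### 1.4. The scaling limits

Let $Q^a_{N,\omega}$ be the law on $C([0,1])$, under $\mathbf P^a_{N,\omega}$, of the linear interpolation of $n/N\mapsto S_n/\sqrt{2pN}$. Let $\mu^{\rm f}_q$ be the law of the Brownian meander multiplied by an independent sign, equal to $+1$ with probability $q$. Define $\mu^{\rm c}_q$ in the same way from the normalized Brownian excursion. Put

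$$\mathsf p_N^{\rm f}:=\frac{A^+}{A^++A^-_N},\qquad\mathsf p_N^{\rm c}:=\frac{A^+B_N^+}{A^+B_N^++A_N^-B_N^-}.$$

Both parameters equal $1$ if $h>0$, and both equal $1/2$ if $\xi\equiv0$. Finally, let $\mathcal V^{\rm f}_R$ be the event that $S$ has a zero in $(R,N]$, and $\mathcal V_R^{\rm c}$ the event that it has a zero in $(R,N-R)$.

Our main result is the following.

**Theorem 1.4 (Scaling limits).** *Let the charges be nonexceptional, and let $a\in\{\mathrm f,\mathrm c\}$.*

1. *If $\mathrm F=0$, and in particular at every critical point, then*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\mathbb E\,\mathbf P^a_{N,\omega}(\mathcal V_R^a)=0,$$
*and the Prokhorov distance between $Q^a_{N,\omega}$ and $\mu^a_{\mathsf p^a_N}$ tends to $0$ in $\mathbb P$-probability.*
2. *If $\mathrm F>0$, there is $C$ such that, $\mathbb P$-a.s., $\mathbf P^a_{N,\omega}(\max_{n\le N}|S_n|>C\log N)\to0$. Hence $Q^a_{N,\omega}$ converges a.s. to the point mass at the zero function.*

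For deterministic charges this gives back parts (1) and (3) of [7, Theorem 1.3]. For disordered charges it covers the whole phase diagram, and it shows that part (2) of that theorem has no counterpart.

The mode of convergence in part 1 cannot be improved.

**Proposition 1.5.** *If $\mathrm F=0$ and $\theta_*<1$, there is $C$ such that, $\mathbb P$-a.s.,*
$$\liminf_{N\to\infty}\mathbf P^{\rm f}_{N,\omega}(S_N>C\log N)=0.$$
*In particular, at a disordered critical point, the convergence in Theorem 1.4(1) with $a=\mathrm f$ fails along a subsequence for almost every $\omega$.*

**Remark 1.6.** Randomness of the charges is not by itself enough for (1.4). Take $p<1/2$, $\xi\equiv0$, bounded i.i.d. $\chi_n$, and $e^{-\zeta_n}=2p+(1-2p)e^{\chi_n}$. Read backward in time, the weighted steps are the transition probabilities of a Markov chain that moves like $S$ away from zero. This chain is recurrent, so $Z_{m,0}\le1$ and $\sum_mZ_{m,0}=\infty$. We do not determine the scaling limits for such random exceptional charges.

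### 1.5. The order of the transition

**Theorem 1.7 (Essential singularity).** *Suppose that $\mathrm F=0$ and that the charges are not exceptional. Then, for $0<\delta\le1$,*
$$\mathrm F(\delta)\le C\exp(-c\,\delta^{-1/3}).$$
*If $h>0$, then also $\widehat{\mathrm F}(\delta)\le C\exp(-c\,\delta^{-1/4})$.*

Thus, for both motivating models with i.i.d. disorder and for every $\lambda>0$, the free energy vanishes faster than any power of the distance to the critical value of $v$.

The work of Derrida and Retaux [11] suggests that the true exponent is $1/2$. This has been proved for their hierarchical recursion [9]. We do not reach that exponent, and we prove no lower bound.

### 1.6. A survey of the literature

*The delocalized region.* For the random copolymer, Giacomin and Toninelli [13] bounded the time spent in the unfavorable solvent by $O(\log N)$ in the interior of this region. They obtained $O(1)$ bounds where the annealed model is strictly delocalized, and they discussed the expected meander limit. Fractional moments give path results in a further part of the region [6]; see also [4].

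For the pinning model, Mourrat [18] proved (1.4) strictly inside the delocalized region. Alexander and Zygouras [1] deduced tightness of the last contact there. These two papers allow general renewal processes, assume all exponential moments, and exclude the critical point. Anomalous behavior along subsequences was observed in [13] and [1], and Proposition 1.5 uses the same mechanism.

*The critical point.* The best earlier bounds we know are $O(N^{2/3}\log N)$ for the number of contacts [19] and $O(\delta^2)$ for the free energy [14, 8]. Whether the exponent $2$ can be increased is listed as an open problem in [6].

*The localized region.* Theorem 1.4(2) is known for i.i.d. charges under stronger moment assumptions; see [15] and its references. We include a proof for completeness.

*Methods.* Lemma 2.3 is the rare stretch strategy of [2]. Fractional moment decompositions for pinning models were developed in [10]. The exponent $\theta_*$, and the idea of restarting at the time when a partition function crosses a level, are modeled on the work of Junk [16] and of Junk and Lacoin [17] on directed polymers. Lemma 3.2 is a form of the usual second moment computation in the marginal case. Relevance of disorder in that case was first proved in [12], and we do not use that result.

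The main new steps are the counting bound of Lemma 2.4, the averaged splitting of Section 3.1, and their combination in Section 5.

### 1.7. Outline of the paper

- Section 2 studies $\theta_*$ and proves the counting bound.
- Section 3 proves Theorem 1.2.
- Section 4 proves Theorems 1.3 and 1.4 and Proposition 1.5.
- Section 5 proves Theorem 1.7.

## 2. A closer look at the order parameter

### 2.1. Moment bounds

By Jensen's inequality and Fatou's lemma, $\mathbb EZ_n^s\le1$ for all $n\in T\mathbb N$ and all finite $s\in[0,\theta_*]$.

Write $\underline n\le n\le\overline n$ for the multiples of $T$ nearest to $n$ from below and from above. We have $Z_{\underline m,\overline n}\ge Z_{\underline m,m}Z_{m,n}Z_{n,\overline n}$. The three factors are independent, and the outer ones have finitely many possible laws. Hence

$$\mathbb EZ_{m,n}^s\le C\,\mathbb EZ^s_{\overline n-\underline m}\le C\qquad(0<s\le\theta_*,\ s<\infty).\tag{2.1}$$

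Set $\rho(s):=\prod_{n=1}^T\mathbb Ee^{s\xi_n}$.

**Lemma 2.1.** *Let $0<s\le\theta_*$ be finite. Then all bond weights have a finite moment of order $s$, we have $\rho(s)\le1$, and*
$$\mathbb EM(i,j)^s\le C(j-i)^{-3s/2}.\tag{2.2}$$
*If $h=0$, then $V$ is deterministic and periodic. If $h>0$ and $s<\theta_*$, then $\rho(s)<1$.*

*Proof.* Since $M(i,j)\le Z_{i,j}$, the moments $\mathbb EM(i,j)^s$ are bounded. By (1.2) and independence, this forces the first two assertions. They in turn give (2.2).

If $h=0$, Jensen's inequality gives $\rho(s)\ge1$, with equality only if every $\xi_n$ is constant. If $h>0$ and $s<\theta_*$, the convex function $\log\rho$ vanishes at $0$, has negative right derivative there, and is nonpositive at some point beyond $s$. So it is negative at $s$. ∎

### 2.2. Favorable stretches

**Lemma 2.2.** *Let $\theta>\theta_*$.*

(a) *There are $\ell\in T\mathbb N$ and $b>1$ such that $\mathbb P(Z_{k\ell}\ge b^k)\ge b^{-k\theta}$ for all $k\ge1$.*

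(b) *For every $n$ and every $x\ge1$ there is a deterministic $n'\in T\mathbb Z$ such that*
$$n<n'\le n+C\log(2x)\qquad\text{and}\qquad\mathbb P(Z_{n,n'}\ge x)\ge c\,x^{-\theta}.$$

*Proof.* (a) By (1.3) it suffices to treat $k=1$. Choose $n\in T\mathbb N$ and $R\in\mathbb N$ such that $\nu:=\mathbb E[Z_n^\theta;Z_n\le e^R]>1$. Since $Z_{rn}$ dominates a product of $r$ independent copies of $Z_n$,

$$\nu^r\le e^\theta+\sum_{j=1}^{rR}e^{\theta(j+1)}\,\mathbb P(Z_{rn}\ge e^j).$$

For large $r$ we have $\nu^r>e^\theta(1+rR)$. So some $j\ge1$ satisfies $\mathbb P(Z_{rn}\ge e^j)\ge e^{-\theta j}$. Take $\ell=rn$ and $b=e^j$.

(b) Choose $c_0\in(0,1)$ with $\mathbb P(Z_{n,\overline n}\ge c_0)\ge1/2$ for all $n$. Take $n'=\overline n+k\ell$, where $k$ is the least integer with $b^k\ge x/c_0$. ∎

**Lemma 2.3.** *If $\theta_*>0$ then $\mathrm F=0$. If $\theta_*<2/3$ then $\mathrm F>0$.*

*Proof.* The first assertion follows from Jensen's inequality.

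For the second, fix $\theta\in(\theta_*,2/3)$, take $\ell,b$ from Lemma 2.2, and set $L=k\ell$. Call $r\ge1$ good if $Z_{(r-1)L,rL}\ge b^k$. These events are independent, with common probability $q\ge b^{-k\theta}$. Let $r_1<r_2<\cdots$ be the good indices, and let $r_0=0$. By (1.3),

$$Z_{r_nL}\ge\prod_{i=1}^n\Big[c\,\big((r_i-r_{i-1})L\big)^{-3/2}\,e^{-|\zeta_{(r_i-1)L}|}\,b^k\Big].$$

We have $r_n/n\to1/q$. Since $\zeta_{(r-1)L}$ is independent of whether $r$ is good, the ergodic theorem shows that the average of the $|\zeta_{(r_i-1)L}|$ tends to $\mathbb E|\zeta_0|$. Take logarithms, divide by $n$, and use concavity of the logarithm:

$$\frac{L\,\mathrm F}q\ge k\log b-\frac32\log\frac Lq-C\ge\Big(1-\frac{3\theta}2\Big)k\log b-\frac32\log(k\ell)-C .$$

Here $C$ does not depend on $k$, so the right side is positive for large $k$. ∎

### 2.3. The counting bound

For $y\ge1$ let $\sigma_y:=\inf\{n\in T\mathbb N:Z_n\ge y\}$. Each time $Z_n$ comes within a factor $x$ of $y$, a favorable stretch may carry it over $y$ in $O(\log x)$ steps. This limits the number of such times before $\sigma_y$.

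**Lemma 2.4.** *Suppose that $0<\theta_*<\theta<\infty$. Then, for all $y\ge1$,*

$$\mathbb P(\sigma_y<\infty)\le y^{-\theta_*}\qquad\text{and}\qquad\mathbb E\sum_{0\le n<\sigma_y}(Z_n\wedge y)^\theta\le C\,y^{\theta-\theta_*}.\tag{2.3}$$

*Proof.* Restart the system at $\sigma_y$, and do so $k$ times in all. The blocks of $T$ charges are i.i.d., so (1.3) and Markov's inequality give

$$\mathbb P(\sigma_y\le N)^k\le\mathbb P\Big(\max_{n\in T\mathbb N,\ n\le kN}Z_n\ge y^k\Big)\le kN\,y^{-k\theta_*}.$$

Take $k$th roots, let $k\to\infty$ and then $N\to\infty$. This proves the first bound.

Now fix $\theta'\in(\theta_*,\theta)$ and $x\ge1$. Let $n'$ be given by Lemma 2.2(b) with exponent $\theta'$. The event

$$E_n:=\{n<\sigma_y,\ Z_n\ge y/x\}$$

depends only on the charges in $(0,n]$, so it is independent of $E_n':=\{Z_{n,n'}\ge x\}$. On $E_n\cap E_n'$ we have $Z_{n'}\ge y$, and hence $n<\sigma_y\le n+C\log(2x)$. Consequently

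$$\sum_{n\ge0}\mathbf 1_{E_n\cap E'_n}\le C\log(2x)\,\mathbf 1_{\{\sigma_y<\infty\}}.$$

Taking expectations,

$$\sum_{n\ge0}\mathbb P(n<\sigma_y,\ Z_n\ge y/x)\le C\,x^{\theta'}\log(2x)\,y^{-\theta_*}.$$

Apply this with $x=2^j$ and use

$$(Z_n\wedge y)^\theta\le\sum_{j\ge0}(2^{1-j}y)^\theta\,\mathbf 1_{\{Z_n\ge2^{-j}y\}}.$$

The resulting series converges because $\theta'<\theta$. ∎

Set $U_s(N):=\sum_{n=0}^N\mathbb EZ_n^s$.

**Corollary 2.5.** (a) *If $0<\theta_*<1$, then for all $m$ and all $y>0$,*
$$\mathbb P\Big(\sum_{n\ge m}Z_{m,n}>y\Big)+\mathbb P\Big(\sum_{l\le m}Z_{l,m}>y\Big)\le C\,y^{-\theta_*}.$$

(b) *If $0<s<\theta_*<\infty$, then $U_s(N)\le N^{1-s/\theta_*+o(1)}$.*

*Proof.* (a) We may assume $y\ge1$. If $\sum_nZ_n>y$, then $\sum_n(Z_n\wedge y)\ge y$. So (2.3) with $\theta=1$ and Markov's inequality bound the first term for $m=0$. For general $m$, use $Z_{\underline m,n}\ge Z_{\underline m,m}Z_{m,n}$ and independence.

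Lemmas 2.2 and 2.4 use only positivity, supermultiplicativity, independence and periodicity. They therefore apply to the array $(Z_{-n,-m})_{m\le n}$, which has the same $\theta_*$. This bounds the second term.

(b) Let $\theta>\theta_*$. By (2.3), the event $\{\sup_nZ_n\ge y\}$ has probability at most $Cy^{-\theta_*}$. On its complement, $\sigma_y=\infty$. Apply Hölder's inequality, using (2.3) on the complement and (2.1) with exponent $\theta_*$ on the event:

$$U_s(N)\le CN^{1-s/\theta}\,y^{(\theta-\theta_*)s/\theta}+CN\,y^{-(\theta_*-s)}.$$

Choose $y=N^{1/(\theta_*-s)}$ and take $\theta$ arbitrarily close to $\theta_*$. ∎

## 3. Summability of the partition function

Corollary 2.5(a) already gives (1.4) when $2/3\le\theta_*<1$. We now show that, for nonexceptional charges, $\theta_*>2/3$ implies a stronger form of summability.

### 3.1. An averaged splitting

For $0\le m<N$, decompose according to the excursion that contains the bond from $m$ to $m+1$:

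$$Z_N=\sum_{0\le i\le m<j\le N}Z_i\,M(i,j)\,Z_{j,N}.\tag{3.1}$$

The two sides of $m$ are decoupled by the inequality

$$(j-i)^{-3/2}\le(m+1-i)^{-3/4}(j-m)^{-3/4}.\tag{3.2}$$

The point $m$ is at our disposal. For $0<\kappa<1$ and $x_i\ge0$,

$$\frac1N\sum_{m=0}^{N-1}\ \sum_{i=0}^m\frac{x_i}{(m+1-i)^{\kappa}}\le CN^{-\kappa}\sum_{i=0}^Nx_i ,\tag{3.3}$$

and the same bound holds for the average of $\sum_{m<j\le N}x_j(j-m)^{-\kappa}$.

**Lemma 3.1.** *Let $2/3<s\le\min(1,\theta_*)$. Then either $U_s(\infty)<\infty$, or $U_s(N)\ge cN^{3s/2-1}$ for all $N\ge1$.*

*Proof.* Write $u(n)=\mathbb EZ_n^s$ and $U=U_s$. Raise (3.1) to the power $s$ and use subadditivity of $x\mapsto x^s$, independence, (2.2) and (3.2). For every $m$ we get

$$u(N)\le C\Big(\sum_{0\le i\le m}\frac{u(i)}{(m+1-i)^{3s/4}}\Big)\Big(\sum_{m<j\le N}\frac{\mathbb EZ_{j,N}^s}{(j-m)^{3s/4}}\Big).$$

By (2.1), $u$ is bounded and $\sum_{j=0}^N\mathbb EZ_{j,N}^s\le CU(N+T)\le CU(N)$. For some $m$, both factors are at most three times their averages. Hence (3.3) gives

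$$u(N)\le CN^{-3s/2}\,U(N)^2 .$$

Since $U(n)\le CU(n-1)$, it follows that

$$\frac1{U(n-1)}-\frac1{U(n)}\le Cn^{-3s/2}.$$

If $U(\infty)=\infty$, summing over $n>N$ yields $1/U(N)\le CN^{1-3s/2}$. ∎

### 3.2. The role of disorder

**Lemma 3.2.** *If the charges are disordered and $\theta_*\ge2$, then $U_1(N)=o(\sqrt N)$.*

*Proof.* Let $n_0\ge3$ be a site as in Definition 1.1, with bond weights $w_1,\dots,w_d$. They are square integrable by Lemma 2.1. The kernel of their covariance matrix $\Gamma$ contains no vector with all entries strictly positive.

We use Stiemke's lemma: a subspace of $\mathbb R^d$ that contains no such vector is orthogonal to some nonzero vector with nonnegative entries. So the range of $\Gamma$ contains a nonzero nonnegative vector. Equivalently, there is a linear combination $\varphi$ of the $w_i-\mathbb Ew_i$ such that

$$\mathbb E\varphi^2=1,\qquad\mathbb E[\varphi w_i]\ge0\ \text{ for all }i,\qquad\mathbb E[\varphi w_i]>0\ \text{ for some }i.$$

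Fix $L\in T\mathbb N$ with $L\ge n_0+2$. Each bond weight at $n_0$ is used by some bridge of length $L$, so $\kappa:=\mathbb E[\varphi Z_L]>0$.

For $t\in L\mathbb N_0$ let $\varphi_t$ be the translate of $\varphi$ by $t$. The products $\varphi_I=\prod_{t\in I}\varphi_t$, over finite sets $I\subset L\mathbb N_0$, are orthonormal. For every path, $\mathbb E[e^{\mathcal H_n}\varphi_I]$ is a product of nonnegative factors.

Let $k\ge1$ and $g_0,\dots,g_k\in L\mathbb N_0$. Cut $[0,n]$, where $n=kL+\sum_rg_r$, into consecutive intervals of lengths $g_0,L,g_1,\dots,L,g_k$. Let $I$ be the set of left ends of the $k$ inserted intervals of length $L$. Keep only the paths that vanish at all cutting points. With $u(g)=\mathbb EZ_g$, this gives

$$\mathbb E[Z_n\varphi_I]\ge\kappa^k\prod_{r=0}^ku(g_r).$$

The pair $(n,I)$ determines $g_0,\dots,g_k$. By Bessel's inequality and $\mathbb EZ_n^2\le1$,

$$\kappa^{2k}\Big(\sum_{g\in L\mathbb N_0,\ g\le R}u(g)^2\Big)^{k+1}\le(k+1)(R+L).$$

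Letting $k\to\infty$ and then $R\to\infty$ gives $\sum_{g\in L\mathbb N_0}u(g)^2\le\kappa^{-2}$. By (1.3), $u(n)\le Cu(L\lceil n/L\rceil)$. So $u$ is square summable, and the Cauchy–Schwarz inequality applied to its tail gives the claim. ∎

### 3.3. Proof of Theorem 1.2

The first assertion is Lemma 2.3. Suppose now that $\mathrm F=0$ and that the charges are not exceptional. If $\theta_*=2/3$, then (1.4) follows from Corollary 2.5(a).

Assume $\theta_*>2/3$. We claim that

$$U_s(\infty)<\infty\quad\text{for some }s\in(2/3,1]\text{ with }s<\theta_*.\tag{3.4}$$

- If $\theta_*\le1$, take $s<\theta_*$ so close to $\theta_*$ that $1-s/\theta_*<3s/2-1$. Corollary 2.5(b) excludes the second alternative of Lemma 3.1.
- If $1<\theta_*<2$, the same argument works with $s=1$.
- If $\theta_*\ge2$, then $\mathbb EZ_n$ is bounded. If it were not summable, the charges would be disordered, since they are not exceptional. Lemmas 3.1 and 3.2 would then contradict each other.

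This proves (3.4). By (2.1), the quantities $\overline U:=\max_m\sum_{n\ge m}\mathbb EZ_{m,n}^s$ and $\sum_{m\le0}\mathbb EZ^s_{m,0}$ are finite. As $s\le1$, (1.4) follows.

It remains to show that the charges are not critical when $\theta_*>2/3$. Let $M+\Delta$ be the excursion weight after either perturbation of Section 1.3, the second being considered only if $h>0$. By Lemma 2.1 and dominated convergence,

$$d(\delta):=\max_i\sum_{j>i}\mathbb E\,\Delta(i,j)^s\longrightarrow0\qquad(\delta\downarrow0).$$

For the second perturbation we use here that $\rho(s)e^{s\delta T}\le1$ for small $\delta$.

In matrix notation, the perturbed partition functions are the entries of $\sum_{k\ge0}Z(\Delta Z)^k$. By subadditivity and independence, the $s$th moments of the entries of any row have sum at most $\sum_k\overline U^{k+1}d(\delta)^k$. This is finite for small $\delta$. The perturbed free energy then vanishes by Jensen's inequality. ∎

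## 4. Proof of Theorems 1.3 and 1.4

### 4.1. The localized regime ($\mathrm F>0$)

We first show that, for $i<j$,

$$\mathbb P\big(e^{-\zeta_j}Z_{i,j}<e^{c(j-i)}\big)\le Ce^{-c(j-i)},\qquad\mathbb P\big(Z^{\rm f}_{i,j}<e^{c(j-i)}\big)\le Ce^{-c(j-i)}.\tag{4.1}$$

For $L\in T\mathbb N$, call the block $[2rL,(2r+1)L]$ good if

$$e^{\zeta_{2rL}}Z_{2rL,(2r+1)L}\ge e^{\mathrm FL/2}.$$

These events are independent, and they have probability at least $3/4$ when $L$ is large. Outside an event of probability $Ce^{-c(j-i)}$, the number $k$ of good blocks contained in $[i+2,j-2]$ is at least $(j-i)/(6L)$.

Pin the path at the ends of these blocks, and fill the $k+1$ remaining gaps with positive excursions. The gaps have mean length at most $6L$. By the arithmetic–geometric mean inequality, both variables in (4.1) are at least

$$e^{k\mathrm FL/2}(cL^{-3/2})^{k+1},$$

with $c$ independent of $L$. This exceeds $e^k$ if $L$ is large, which proves (4.1).

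By supermultiplicativity, the $\mathbf P^a_{N,\omega}$-probability of a positive excursion from $i$ to $j$ is at most $e^{\zeta_j}/Z_{i,j}$. The probability of a positive incomplete excursion starting at $i$ is at most $1/Z^{\rm f}_{i,N}$.

Negative excursions are handled by exchanging the solvents. The new free energy is $\mathrm F+h>0$, and the proof of (4.1) did not use the sign of $h$. A union bound now gives, for $C$ and $N$ large,

$$\mathbb E\,\mathbf P^a_{N,\omega}(\text{some excursion in }[0,N]\text{ is longer than }C\log N)\le N^{-2}.$$

This is summable in $N$, and the height of an excursion is at most its length. Theorem 1.4(2) follows. ∎

### 4.2. The delocalized regime ($\mathrm F=0$)

Given $D>0$ and $N$, call $m\in\{0,\dots,N-1\}$ *regular* if

$$\chi_{m+1}\le D\qquad\text{and}\qquad V_j-V_i\le D\ \text{ for all }0\le i\le m<j\le N.$$

Let $\Omega_N$ be the event that at least $N/2$ points are regular.

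**Lemma 4.1.** *If $\mathrm F=0$ and $D$ is large, then $\mathbb P(\Omega_N)\ge1-Ce^{-cN}$.*

*Proof.* For large $D$, the condition on $\chi$ fails at more than $N/4$ points only with exponentially small probability. If $h=0$, then $V$ is bounded by Lemmas 2.1 and 2.3, and we are done.

If $h>0$, the same lemmas give $\rho(1/3)<1$, so

$$\mathbb Ee^{(V_j-V_i)/3}\le Ce^{-c(j-i)}.\tag{4.2}$$

Thus $\mathbb P(V_j-V_i>D)\le\varepsilon^2e^{-c(j-i)}$, where $\varepsilon\to0$ as $D\to\infty$.

Suppose that the intervals $[i,j)$ with $V_j-V_i>D$ cover more than $N/4$ points. A minimal subcover splits into two families of disjoint intervals, and one of them covers more than $N/8$ points. There are at most $\binom Nk^2$ families of $k$ disjoint intervals, and the corresponding increments of $V$ are independent. So this event has probability at most

$$e^{-cN/8}\sum_k\binom Nk^2\varepsilon^{2k}\le e^{-cN/8}(1+\varepsilon)^{2N},$$

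which is exponentially small for large $D$. ∎

Fix such a $D$. If $m$ is regular and $0\le i\le m<j\le N$, then by (1.2) and (3.2),

$$M(i,j)\le Ce^{\zeta_j}(m+1-i)^{-3/4}(j-m)^{-3/4}.$$

So (3.1) gives, for regular $m$,

$$Z_N\le Ca_mb_m,\qquad a_m:=\sum_{0\le i\le m}\frac{Z_i}{(m+1-i)^{3/4}},\qquad b_m:=\sum_{m<j\le N}\frac{e^{\zeta_j}Z_{j,N}}{(j-m)^{3/4}}.\tag{4.3}$$

For the rest of this subsection the charges are nonexceptional, so (1.4) holds. We write $Z^a_N(\mathcal V)$ for the partition function restricted to an event $\mathcal V$. A family $X_{N,R}$ is called *negligible* if, for every $\varepsilon>0$,

$$\lim_{R\to\infty}\limsup_{N\to\infty}\mathbb P(|X_{N,R}|>\varepsilon)=0.$$

**Lemma 4.2.** *The families $N^{3/2}Z_N^{\rm c}(\mathcal V_R^{\rm c})$ and $N^{1/2}Z_N^{\rm f}(\mathcal V_R^{\rm f})$ are negligible.*

*Proof. The constrained case.* Let $a'_m$ be the part of $a_m$ with $i>R$, and $b'_m$ the part of $b_m$ with $j<N-R$. On $\mathcal V_R^{\rm c}$, the excursion in (3.1) has $i>R$ or $j<N-R$. Hence, for regular $m$,

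$$Z_N^{\rm c}(\mathcal V_R^{\rm c})\le C(a'_mb_m+a_mb'_m).$$

Each of these four sums exceeds ten times its average over $m$ at fewer than $N/10$ points. On $\Omega_N$ there is therefore a regular $m$ at which none of them does. By (3.3),

$$N^{3/2}Z_N^{\rm c}(\mathcal V_R^{\rm c})\le C\Big(B_N^+\sum_{i>R}Z_i+A^+\sum_{j<N-R}e^{\zeta_j}Z_{j,N}\Big).$$

The laws of the backward sums depend only on $N$ modulo $T$. So the right side is negligible by (1.4) and (1.5).

*The free case.* Let $m$ be regular. The paths in $\mathcal V^{\rm f}_R$ with no zero in $(m,N]$ have total weight at most

$$C\sum_{R<i\le m}Z_i(N-i)^{-1/2}\le CN^{1/4}a'_m .$$

The other paths have total weight at most $Ca_mb^{\rm f}_m$, where $b_m^{\rm f}$ is defined like $b_m$ with $Z^{\rm f}_{j,N}$ in place of $Z_{j,N}$. Choosing $m$ as before, we get on $\Omega_N$

$$N^{1/2}Z_N^{\rm f}(\mathcal V_R^{\rm f})\le C\sum_{i>R}Z_i+\frac{CA^+}N\sum_{j=1}^Ne^{\zeta_j}Z^{\rm f}_{j,N}.\tag{4.4}$$

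Let $N'$ be the least multiple of $T$ with $N'\ge N+2$. The variables $Y_N:=\sum_{N<n\le N'}(|\xi_n|+|\zeta_n|)$ form a tight sequence. For $k\le N$, (1.2) gives $M^{\rm f}(k,N)\le C(N-k+1)e^{Y_N}M(k,N')$. Hence

$$Z^{\rm f}_{j,N}\le C(N-j+1)e^{Y_N}Z_{j,N'}.$$

Now $N^{-1}\sum_{j=1}^N(N-j+1)e^{\zeta_j}Z_{j,N'}$ is stochastically dominated by

$$\sum_{l\ge0}\min(1,l/N)\,e^{\zeta_{-l}}Z_{-l,0},$$

which tends to $0$ a.s. by dominated convergence. So the right side of (4.4) is negligible. ∎

*The long excursion and its sign.* Let $N>2R+2$. A constrained path outside $\mathcal V_R^{\rm c}$ has one excursion from some $i\le R$ to some $j\ge N-R$. The paths for which this excursion is positive have total weight

$$\frac12\sum_{i=0}^R\ \sum_{j=N-R}^NZ_i\,K(j-i)\,e^{\zeta_j}Z_{j,N}.$$

For a negative excursion, each term carries the extra factor $e^{V_j-V_i}$.

For fixed $R$ we have $K(j-i)/K(N)\to1$ uniformly. If $h>0$, the extra factors tend to $0$ a.s. by the law of large numbers. If $h=0$, they are bounded and equal $e^{V_N-V_i}e^{V_j-V_N}$. After division by $K(N)/2$, the two weights therefore differ from $A^+B_N^+$ and $A_N^-B_N^-$ by negligible terms.

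In the free case the positive weight is $\frac12\sum_{i\le R}Z_i\overline K(N-i)$, and the extra factor is $e^{V_N-V_i}$. After division by $\overline K(N)/2$, the two weights differ from $A^+$ and $A^-_N$ by negligible terms.

Since $A^+\ge1$ and $B_N^+\ge e^{\zeta_N}$, these facts and Lemma 4.2 prove Theorem 1.3. They also show that $\mathbf P^a_{N,\omega}(\mathcal V^a_R)$ is negligible, and that the probability of a positive long excursion differs from $\mathsf p^a_N$ by a negligible term.

Given its endpoints and its sign, the long excursion has the same conditional law as under $\mathbf P$, because (1.1) does not depend on its shape. Outside this excursion, $|S_n|\le R$. We conclude with two classical invariance principles:

- Conditioned on $S_1,\dots,S_n>0$, the rescaled walk of length $n$ converges to the Brownian meander [3].
- Conditioned on $S_1,\dots,S_{n-1}>0$ and $S_n=0$, it converges to the normalized Brownian excursion [5].

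Letting $N\to\infty$ and then $R\to\infty$ proves Theorem 1.4(1). ∎

### 4.3. Proof of Proposition 1.5

Choose $\theta\in(\theta_*,1)$ and $\varepsilon>0$ with $\theta(1+\varepsilon)<1$. For $n\in T\mathbb N$, let $n'$ be given by Lemma 2.2(b) with $x=n^{1+\varepsilon}$. Put

$$X_n:=|\xi_n|+|\zeta_n|+|\chi_n|.$$

Comparing $M^{\rm f}(i,n)$ with $M(i,n)$ gives $Z_n^{\rm f}\le Cne^{X_n}Z_n$. A path with $S_{n'}>n'-n$ is positive on $[n,n']$, so it collects no energy after time $n$. Therefore

$$\mathbf P^{\rm f}_{n',\omega}(S_{n'}>n'-n)\le\frac{Z_n^{\rm f}}{Z_nZ_{n,n'}}\le\frac{Cne^{X_n}}{Z_{n,n'}}.$$

For a large constant $C_1$, the event $\{X_n\le C_1,\ Z_{n,n'}\ge n^{1+\varepsilon}\}$ has probability at least $cn^{-\theta(1+\varepsilon)}$. It depends only on the charges in $[n,n+C\log n]$. Along a sequence of $n$ with suitable logarithmic spacings, these events are independent and their probabilities are not summable. Infinitely many of them occur a.s., which proves the first assertion.

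The second assertion follows because $\theta_*=2/3$ at a disordered critical point and $\mathsf p_N^{\rm f}$ is bounded away from zero. ∎

## 5. Proof of Theorem 1.7

If $\theta_*>2/3$, the perturbed free energies vanish for small $\delta$ by Section 3.3, and the bounds follow. So we assume $\theta_*=\gamma:=2/3$. Throughout this section, $N\in T\mathbb N$ is large and $\Lambda:=N^3$.

### 5.1. The critical moment

**Lemma 5.1.** *For every $m$,*
$$\sum_{n=0}^N\mathbb E(Z_{m,m+n}\wedge\Lambda)^\gamma\le C(\log N)^3 .$$

*Proof.* The estimates we use hold from any starting point, so we take $m=0$. Fix $1\le n\le N$. For $0\le k<n$, let $a_k,b_k$ be as in (4.3), with $n$ in place of $N$. For each $k$ these two variables are independent, and $a_k\le A^+$, $b_k\le B_n^+$. By Corollary 2.5(a) and (1.5),

$$\mathbb P(A^+>y)+\mathbb P(B_n^+>y)\le Cy^{-\gamma}.\tag{5.1}$$

The function $\psi(x):=(x\wedge\Lambda^2)^\gamma$ is concave and nondecreasing. So (3.3) and (5.1) give

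$$\frac1n\sum_{k=0}^{n-1}\mathbb E\psi(a_k)\le\mathbb E\psi(Cn^{-3/4}A^+)\le Cn^{-1/2}\,\mathbb E(A^+\wedge n\Lambda^2)^\gamma\le Cn^{-1/2}\log N,$$

and likewise for $b_k$. Hence there is a deterministic set $\mathcal K$ of at least $4n/5$ indices on which both $\mathbb E\psi(a_k)$ and $\mathbb E\psi(b_k)$ are at most $Cn^{-1/2}\log N$.

On $\Omega_n$, at least $3n/10$ elements of $\mathcal K$ are regular. If also $A^+\le\Lambda^2$ and $B_n^+\le\Lambda^2$, then (4.3) yields

$$Z_n^\gamma\le\frac Cn\sum_{k\in\mathcal K}\psi(a_k)\psi(b_k).$$

By independence, Lemma 4.1 and (5.1),

$$\mathbb E(Z_n\wedge\Lambda)^\gamma\le\frac{C(\log N)^2}n+C\Lambda^\gamma\big(e^{-cn}+\Lambda^{-2\gamma}\big).$$

The last term is $O(N^{-2})$ when $n\ge C_1\log N$ with $C_1$ large. For smaller $n$, use (2.1). Summing over $n$ completes the proof. ∎

### 5.2. A differential inequality

Let $Z^\delta_{m,n}$ be the partition function with $\zeta$ replaced by $\zeta+\delta$. Define

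$$\mathcal G_{m,n}:=\{Z_{i,j}\le\Lambda\text{ for all }m\le i\le j\le n\},\qquad f_{m,n}(\delta):=\mathbb E\big[(Z^\delta_{m,n})^\gamma;\mathcal G_{m,n}\big].$$

The events $\mathcal G_{m,n}$ do not depend on $\delta$. By Corollary 2.5(a),

$$1-\mathbb P(\mathcal G_{0,N})\le CN\Lambda^{-\gamma}=C/N.$$

Differentiating in $\delta$ counts the contacts:

$$\partial_\delta Z^\delta_{m,n}=\sum_{m<k\le n}Z^\delta_{m,k}Z^\delta_{k,n}.$$

Each term is at most $Z^\delta_{m,n}$. As $\gamma<1$, this implies

$$\partial_\delta(Z^\delta_{m,n})^\gamma\le\sum_{m<k\le n}(Z^\delta_{m,k}Z^\delta_{k,n})^\gamma.$$

Since $\mathcal G_{m,n}\subset\mathcal G_{m,k}\cap\mathcal G_{k,n}$, independence gives $f'_{m,n}\le\sum_{m<k\le n}f_{m,k}f_{k,n}$. By periodicity, the function

$$W(\delta):=\sum_{m=0}^{T-1}\ \sum_{n=m}^{m+N}f_{m,n}(\delta)$$

satisfies $W'\le W^2$. Hence $1/W(\delta)\ge1/W(0)-\delta$. By Lemma 5.1, $W(\delta)\le C(\log N)^3$ whenever $0\le\delta\le c(\log N)^{-3}$.

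We now use $\log^+x\le x^\gamma/\gamma$ on $\mathcal G_{0,N}$, and $Z_N^\delta\le e^{\delta N}Z_N$ on its complement. Since $\mathbb EZ_N^\gamma\le1$, we obtain for such $\delta$

$$\mathbb E\log^+Z_N^\delta\le\frac{W(\delta)}\gamma+\mathbb E\log^+Z_N+C\delta\le C(\log N)^3 .\tag{5.2}$$

### 5.3. From finite volume to the free energy

Let $X_n$ be as in Section 4.3, and let $0\le i<N<j$. We have $K(j-i)\le CN^{3/2}K(N-i)K(j-N)$, and $1+e^{x+y}\le(1+e^x)(1+e^y)$ for all real $x,y$. So (1.2) gives

$$M(i,j)\le CN^{3/2}e^{X_N+X_{N+1}}M(i,N)M(N,j).$$

Summing over the paths that have no zero at $N$, we get for $n>N$

$$Z_{0,n}\le\big(1+CN^{3/2}e^{X_N+X_{N+1}}\big)Z_{0,N}Z_{N,n}.$$

Iterating along the multiples of $N$ yields

$$\mathrm F\le\frac{\mathbb E\log Z_N+C\log N}N.\tag{5.3}$$

This argument applies to the perturbed charges as well, uniformly in $\delta\in[0,1]$. With (5.2), it gives

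$$\mathrm F(\delta)\le\frac{C(\log N)^3}N\qquad\text{whenever }\delta\le c(\log N)^{-3}.$$

For small $\delta$, the largest admissible $N\in T\mathbb N$ gives the first bound of the theorem. The remaining values of $\delta$ are absorbed in the constant.

Now let $h>0$, and let $\widehat Z_N^\delta$ be the partition function with all three charges raised by $\delta$. By (4.2), there are $h'>0$ and $C_1$ such that, with probability at least $1-1/N$,

$$V_j-V_i\le-h'(j-i)\qquad\text{for all }0\le i<j\le N\text{ with }j-i\ge C_1\log N.$$

Work on this event, with $\delta\le h'/2$. For an excursion of length $\ell=j-i$, the ratio

$$\frac{1+e^{V_j-V_i+\delta\ell}}{1+e^{V_j-V_i}}$$

is at most $e^{C_1\delta\log N}$ if $\ell<C_1\log N$. Otherwise it is at most $1+\delta\ell e^{-h'\ell/2}\le e^{C\delta}$. Every excursion weight is therefore multiplied by at most $e^{\delta'}$, where $\delta':=C\delta\log N$. This means that $\widehat Z_N^\delta\le Z_N^{\delta'}$.

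Off the event we use $\widehat Z^\delta_N\le e^{3\delta N}Z_N$. By (5.2) and (5.3),

$$\widehat{\mathrm F}(\delta)\le\frac{C(\log N)^3}N\qquad\text{whenever }\delta\le c(\log N)^{-4}.$$

The largest admissible $N$ gives the second bound. ∎
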